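\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Sad}{Sad}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\eps}{\varepsilon}
\title[Zeta functions without Axiom A]{Dynamical zeta functions for three-dimensional flows without Axiom A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ruelle zeta function of the saddle orbits of any smooth three-dimensional flow with hyperbolic fixed points is holomorphic in $\Re\lambda>h/2$, where $h$ is the topological entropy. The constant $1/2$ is optimal. For flows without fixed points we also construct Pollicott--Ruelle resonances in this half-plane. The proof uses Yomdin theory and the de Rham complex in place of hyperbolicity.
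\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $\mathcal M$ be a closed three-dimensional manifold, $\varphi^t=\exp(tX)$ a $C^\infty$ flow on it, and $h$ its topological entropy. Of the conditions which make up Axiom A we keep only one: \emph{every fixed point is hyperbolic}. Fix $\kappa>1$. Call a $2\times2$ matrix a \textbf{$\kappa$-saddle} if its eigenvalues satisfy $|\mu_u|\ge\kappa$ and $|\mu_s|\le\kappa^{-1}$. A closed orbit is a $\kappa$-saddle if its linearized Poincar\'e map is one.

\begin{theo}\label{t:1}
The product over the primitive $\kappa$-saddles $\gamma^\sharp$, with periods $T_{\gamma^\sharp}$,
\begin{equation}\label{e:zeta}
\zeta(\lambda)=\prod_{\gamma^\sharp}\big(1-e^{-\lambda T_{\gamma^\sharp}}\big),
\end{equation}
converges for $\Re\lambda>h$ and extends holomorphically to $\Re\lambda>h/2$. Its zeros in this half-plane do not depend on $\kappa$.
\end{theo}

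For an Axiom A flow, \eqref{e:zeta} omits only finitely many closed orbits. In general some restriction is necessary, because the number of all closed orbits can grow superexponentially \cite{Ka,As}. The theorem applies to the geodesic flow of every metric on a closed surface and to flows with persistent homoclinic tangencies. It also applies to the Lorenz equations, compactified outside a trapping region, whenever their equilibria are hyperbolic. No orientability is assumed.

The constant $1/2$ cannot be lowered:

\begin{theo}\label{t:2}
For each $\theta<1/2$ there is a flow as above, with $h>0$, for which $\zeta$ has a natural boundary on a line $\Re\lambda=\sigma_0$ with $\sigma_0>\theta h$.
\end{theo}

The same method defines resonances. Let $E\subset T^*\mathcal M$ be the annihilator of $X$.

\begin{theo}\label{t:3}
If $X$ has no zeros, then the resolvent
$$
\int_0^\infty e^{-\lambda t}(\varphi^t)^*\,dt:\ C^\infty(\mathcal M;E)\to\mathcal D'(\mathcal M;E),\qquad\Re\lambda\gg1,
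$$
extends meromorphically to $\Re\lambda>h/2$, with poles of finite rank.
\end{theo}

The question of continuing zeta functions of flows goes back to Smale \cite{Sm}. Continuation to $\mathbb C$ was obtained for Anosov flows by Giulietti--Liverani--Pollicott \cite{GLP} and Dyatlov--Zworski \cite{DZ}, and for orientable Axiom A flows by Dyatlov--Guillarmou \cite{DG}. Theorems \ref{t:1} and \ref{t:2} determine how much of this survives in dimension three without uniform hyperbolicity.

The closest earlier result is for discrete time. Liao--Tong \cite{LT} continued the Artin--Mazur zeta function of a smooth surface diffeomorphism beyond its disc of convergence, counting the orbits with exponents bounded away from zero. This followed work of Burguet \cite{Bu2} and Buzzi--Crovisier--Sarig \cite{BCS2}. For general three-dimensional flows, symbolic codings give lower bounds on the number of closed orbits \cite{LS,BCLLY,LL}, but we know of no earlier continuation theorem in the literature. The threshold $h/2$ appears in the work of Burguet--Luo--Yang \cite{BLY} on homoclinic classes of measures.

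The proof has two parts. On a two-dimensional cross-section only $1$-forms feel the entropy. An exact $1$-form can be propagated as a function, and a coexact one as a $2$-form. In \S\ref{s:half} we arrange that at most half of the time is spent in degree one. The use of a homotopy for $d$ comes from kneading theory \cite{MT,BR,Bai}. Traces on forms count orbits with signs, and in \S\S\ref{s:count}--\ref{s:signs} we remove the signs by a bond expansion of Fortuin--Kasteleyn type \cite{FK}. There we use the principle that orbit segments without expansion carry no entropy, which is familiar from \cite{BCS1}. We obtain no bounds as $|\operatorname{Im}\lambda|\to\infty$.

\section{Review of Yomdin theory}

Throughout, $\eps>0$ is small and $r=\lceil\eps^{-10}\rceil$. The letter $\Lambda$ and the constants in $O(\eps)$ depend only on $X$. The letter $C$ may also depend on the parameters chosen so far, but never on the length of an orbit. All of these may change from line to line.

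Embed $\mathcal M$ in a Euclidean space. A \textbf{chart} of dimension $d\in\{1,2\}$ is a $C^r$ map on $[0,1]^d$ whose derivatives of orders $1,\dots,r$ have norm at most $1$. A \textbf{reparametrization} is a chart with values in $[0,1]^d$, required to be affine if $d=1$. Subdividing the cube reduces derivatives by any fixed factor at a bounded cost.

\begin{prop}[\cite{Yo,Gr,Bu1}]\label{p:YG}
(1) Suppose that $\psi:[0,1]^d\to\mathbb R^D$ has $r$-th derivative bounded by $L\ge1$, and let $B$ be a unit ball. Then $\psi^{-1}(B)$ is covered by $C_{r,D}L^{d/r}$ reparametrizations $\theta$ such that $\psi\theta$ is a chart.

(2) A closed semialgebraic subset of $[0,1]^2$ of dimension at most $d$ is a union of images of $d$-dimensional charts. Their number is bounded in terms of $r$ and of the number and degrees of the defining polynomials.
\end{prop}

For $d=1$, affine maps suffice in (1) by Taylor's formula and Markov's inequality. Taylor's formula also gives what we call \emph{polynomial approximation}: if a function on $[0,1]^d$ has $C^r$ norm at most $Ce^{\Lambda T}$, then on each of $Ce^{\eps^4T}$ subcubes it is $Ce^{-T/\eps^5}$-close in $C^1$ to a polynomial of degree less than $r$.

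Let $B(x,t,\rho)$ be the set of points whose orbit stays within $\rho$ of that of $x$ during $[0,t]$.

\begin{lemm}\label{l:Y}
There is $\rho_0>0$ such that for every $\rho>0$ the following holds, uniformly in $t,U\ge0$ and in the chart $\psi$ in $\mathcal M$.
\begin{enumerate}
\item $\mathcal M$ is covered by $Ce^{(h+\eps)t}$ balls $B(\cdot,t,\rho)$.
\item $\psi^{-1}B(x,t,\rho_0)$ is covered by $Ce^{\eps t}$ reparametrizations $\theta$ such that all $\varphi^s\psi\theta$, $0\le s\le t$, are charts.
\item Let $Y$ be the set of $y$ such that $|d(\varphi^s\psi)(y)\xi\wedge X|\le e^U|\xi|$ for all $\xi$ and $0\le s\le t$. Then $\psi(Y)$ is covered by $Ce^{O(\eps)t+2U}$ balls $B(\cdot,t,\rho)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (1) is the definition of $h$. Put $F=\varphi^{n_1}$ and $L=C_re^{\Lambda n_1}$. If $\rho_0$ is small depending on $n_1$ and the derivatives of $\psi$ are at most $\rho_0$, then those of $F\psi$ are at most $L\rho_0$. For large $n_1$ we have $C_rL^{4/(r-1)}\le e^{\eps n_1}$. Iterating Proposition \ref{p:YG}(1) at scale $\rho_0$ proves (2).

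For (3), suppose first that $|d(\varphi^s\psi)|\le C_1$ on $Y$ for $0\le s\le t$. After subdivision this bound is $\rho_0$, and reparametrizations preserve it. At each stage of the above iteration, cut the cube into cubes of side about $L^{-1/(r-1)}$. On each of them $F\psi/\rho_0$ is at bounded $C^1$ distance from a polynomial $p$ of degree less than $r$. By Proposition \ref{p:YG}(2), $p(\{|dp|\le C_r\})$ lies in $C_r$ unit balls. So $F\psi(Y)$ lies in $C_rL^{2/(r-1)}$ balls of radius $\rho_0$. The iteration then gives $Ce^{\eps t}$ charts, and a last subdivision gives the required balls.

In general, take $n_2$ large and subdivide into $Ce^{2U}$ cubes to replace $e^U$ by $e^{-\Lambda n_2}$. Divide each orbit alternately into waiting periods and active periods. A waiting period, possibly empty, lasts until the first integer time at which $|X|\ge c_0$. Here $c_0>0$ is so small that a waiting orbit stays within $\rho_0$ of one fixed point. An active period has duration $n_2$. There are at most $Ce^{\eps t}$ patterns of periods, and we fix one.

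During a waiting period the relevant points lie in boundedly many balls. At the start of an active period the derivative of the current chart, at points of $Y$, is a bounded multiple of $X$ plus $O(e^{-\Lambda n_2})$. It therefore stays below a constant $C_1$ independent of $n_2$, and the first case applies. Using (2) in each period, we get $C^{1+t/n_2}e^{O(\eps)t}$ charts for each initial cube, with $C$ independent of $n_2$. This proves (3).
\end{proof}

\section{Reduction to return maps}

Let $O$ be a neighborhood of the fixed points whose closure contains no other full orbit. Choose a finite union $\Sigma$ of transversal open discs with disjoint closures, and a compact $\Sigma_0\subset\Sigma$ which every point outside $O$ reaches within time $1$. Take $\chi\in C_c^\infty(\Sigma;[0,1])$ equal to $1$ near $\Sigma_0$, and a compact neighborhood $\Sigma_1\subset\Sigma$ of its support. We identify $\Sigma$ with a subset of a small square in the torus $\mathbb T^2$.

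Fix $\delta\in(0,1)$ such that successive crossings of $\Sigma$ are more than $2\delta$ apart in time. For $\ell\in\delta\mathbb N$ let $f_\ell(x)=\varphi^{\tau_\ell(x)}(x)$ be the crossing with $|\tau_\ell(x)-\ell|<\delta$, when there is one. This is a diffeomorphism between open subsets of $\Sigma$. Put
$$
D_\ell=\{x\in\Sigma_1:\ f_\ell(x)\in\Sigma_1,\ |\tau_\ell(x)-\ell|\le0.9\delta\}.
$$
Fix $\rho\ll\rho_0$. A \textbf{cell} is a set $D_\ell\cap B(x,\ell,\rho)$, and its \emph{enlargement} is $D_\ell\cap B(x,\ell,2\rho)$.

\begin{lemm}\label{l:cells}
(1) The set $D_\ell$ is covered by $Ce^{(h+\eps)\ell}$ cells. Those of its points which cross $\Sigma_0$ at most $j$ times during $[0,\tau_\ell]$ are covered by $C^{j+1}e^{\eps\ell}$ cells.

(2) Let $\psi$ be a chart in $\mathbb T^2$ and $B$ an enlarged cell. Then $\psi^{-1}(B)$ is covered by $Ce^{\eps\ell}$ reparametrizations $\theta$ such that $f_\ell\psi\theta$ and $\varphi^s\psi\theta$, $0\le s\le\ell$, are defined and are charts. The same holds with time reversed.
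\end{lemm}

\begin{proof}
Near $D_\ell$, the map $f_\ell$ is $\varphi^\ell$ followed by a fixed smooth projection along the flow. So Lemma \ref{l:Y} gives everything except the second claim in (1). An orbit as in that claim lies in $O$ outside $j+1$ unit intervals of time. By compactness it is within $\rho/2$ of a fixed point outside $C(j+1)$ of the intervals $[i,i+1]$. There are at most $C^{j+1}e^{\eps\ell}$ ways to choose these intervals, the approximate orbit on each, and the fixed points in between.
\end{proof}

A \textbf{word} $w=(\ell_0,\dots,\ell_{n-1})$ has $n$ \emph{steps} and \emph{length} $T=|w|=\sum\ell_i$. Put $f_w=f_{\ell_{n-1}}\cdots f_{\ell_0}$. For $x=x_0$ in its domain, let $x_i$ be the successive images and $0=t_0<\dots<t_n$ the times at which they are reached. We call the indices $i$ \emph{junctions}. A \textbf{cylinder} is a set $\{x:x_i\in B_i,\ 0\le i<n\}$, where the $B_i$ are cells.

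Let $\nu$ be a smooth radial probability density supported in the unit disc, and let $\nu_\eta$ be its rescaling to radius $\eta$. We always take
$$
\eta=e^{-T/\eps}.
$$
A \emph{perturbation} of $f_w$ is obtained by inserting independent translations with law $\nu_\eta$ after some of the steps, including the last.

The $C^2$ norm of $f_w$ is at most $e^{\Lambda T}$. So the implicit function theorem gives the following facts about fixed points whose orbits lie in the sets $D_{\ell_i}$. The $\kappa$-saddles of $f_w$ are $C^{-1}e^{-\Lambda T}$-separated. For large $T$, each has a unique continuation to any perturbation, at distance at most $\eta^{1/2}$. Conversely, every $2\kappa$-saddle of a perturbation is the continuation of a $\kappa$-saddle.

\begin{lemm}\label{l:few}
The expected number of fixed points of a perturbation whose perturbed orbit follows a given sequence of enlarged cells is at most $C^ne^{O(\eps)T}$.
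\end{lemm}

\begin{proof}
Fix all translations but the last, and let $F$ be the resulting map. By Lemma \ref{l:cells}, the relevant points are covered by $C^ne^{\eps T}$ charts $\psi$ for which $F\psi$ is a chart. By the area formula each contributes at most $\int\nu_\eta(\Xi)|\det d\Xi|$, where $\Xi=\psi-F\psi$. Polynomial approximation of $\Xi$ changes this by $O(1)$. By B\'ezout's theorem each subsquare then contributes at most $r^2$.
\end{proof}

Every closed orbit meets $\Sigma_0$. Taking $n=1$, we get the following bounds for $\kappa$-saddles $\gamma$, primitive or not:
\begin{equation}\label{e:apriori}
\begin{gathered}
\#\{\gamma:T_\gamma\le T\}\le Ce^{(h+O(\eps))T},\\
\#\{\gamma:T_\gamma\le T,\ \gamma\text{ crosses $\Sigma_0$ at most $j$ times}\}\le C^{j+1}e^{O(\eps)T}.
\end{gathered}
\end{equation}

Since $\Sigma$ has a boundary, we use it in a smoothed form. \emph{Mark} each crossing $y$ of an orbit independently with probability $\chi(y)^2$. Let $n_\gamma$ be the number of marks on $\gamma$ and $T_\gamma^\sharp$ its primitive period, and put
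$$
\zeta(\lambda,z)=\exp\Big(-\sum_{\gamma\text{ a $\kappa$-saddle}}\frac{T^\sharp_\gamma}{T_\gamma}e^{-\lambda T_\gamma}\,\mathbb E z^{n_\gamma}\Big).
$$
Let $p_{\ell,j}(x)$ be the probability of exactly $j-1$ marks during $(0,\tau_\ell(x))$. Take $\chi_1\in C_c^\infty((-0.8\delta,0.8\delta);[0,1])$ whose translates by $\delta\mathbb Z$ sum to $1$. For a large integer $N$ and $c\in(0,1)$, define smooth compactly supported functions
$$
g_\ell=\chi\cdot(\chi\circ f_\ell)\,\chi_1(\tau_\ell-\ell)\big(cz^Np_{\ell,N}+(1-c)z^{N+1}p_{\ell,N+1}\big)e^{-\lambda\tau_\ell},
$$
and put $g_w(x)=\prod_ig_{\ell_i}(x_i)$.

Only $\ell\ge N\delta$ occur, and from now on we use only these. For large $N$, the number of words of length at most $T$ is then at most $e^{\eps T}$. The same bound holds for $\prod_iC\ell_i^C$ whenever $C$ is independent of $N$. We absorb such factors without comment.

Let $K_\ell\subset D_\ell$ consist of the points with at most $N+2$ crossings of $\Sigma_0$ during $[0,\tau_\ell]$. It contains the $e^{-\Lambda\ell}$-neighborhood of the support of $g_\ell$. By Lemma \ref{l:cells} there is $\ell_*=\ell_*(N)$ such that $K_\ell$ is covered by $e^{2\eps\ell}$ cells when $\ell>\ell_*$. Steps with $\ell\le\ell_*$ are called \emph{regular}. Put $K_w=\{x:x_i\in K_{\ell_i},\ 0\le i<n\}$, and let $\Sad(w)$ be the set of $\kappa$-saddle fixed points of $f_w$ in $K_w$.

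For $\Re\lambda\gg1$ and $|z|^{N+1}<2$ we have
\begin{equation}\label{e:Z}
Z(\lambda,z):=\exp\Big(-\sum_w\frac1n\sum_{x\in\Sad(w)}g_w(x)\Big)=\prod_{\vartheta^{N+1}=c\vartheta+1-c}\zeta(\lambda,\vartheta z).
\end{equation}
Indeed, the sum counts closed orbits together with a subset of their marks in which each gap is $N$ or $N+1$, with weight $c$ or $1-c$ respectively. For $j$ cyclically ordered marks the total weight of these subsets is $\sum_\vartheta\vartheta^j$, since $1-cz^N-(1-c)z^{N+1}=\prod_\vartheta(1-\vartheta z)$.

The main step towards Theorem \ref{t:1} is

\begin{prop}\label{p:main}
Let $h/2<\sigma<h+1$. If $\eps$ is small and $N$ is large, then for every $c\in(0,1)$ the function $Z$ extends holomorphically to $\{\Re\lambda>\sigma,\ |z|^{N+1}<2\}$.
\end{prop}

From now on $(\lambda,z)$ lies in a bounded subset of this domain. In particular $|g_w|\le e^{(\eps-\sigma)|w|}$.

\section{Counting weakly hyperbolic orbits}\label{s:count}

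For $x\in\Sigma$ consider the positive definite forms $q_t(\xi)=|d\varphi^t(x)(\xi\wedge X)|^2$ on the plane $T_x\Sigma$. They satisfy $q_t\le\Lambda q_{t'}$ for $|t-t'|\le1$. The next two lemmas hold for any measurable family with this property. Put
$$
Q(a,b)=\int_a^bq_t\,dt,\qquad V(a,b)=\tfrac12\log\det Q(a,b).
$$
For $b-a\ge1$ both $\partial_bV$ and $-\partial_aV$ lie in $[0,\Lambda]$. Moreover,
$$
\partial_a\partial_bV=\tfrac12\tr(Q^{-1}q_aQ^{-1}q_b)\ge0.
$$
For a step $[t_i,t_{i+1}]\subset[a+1,b-1]$ define
$$
U_i^+(a)=V(a,t_{i+1})-V(a,t_i),\qquad U_i^-(b)=V(t_i,b)-V(t_{i+1},b).
$$
These measure the new expansion produced by the step in forward and in backward time. They decrease as $[a,b]$ grows, and they are bounded on regular steps. Our measure of hyperbolicity is
$$
m(a,b)=\sum_i\min\big(U_i^+(a),U_i^-(b)\big),
$$
where the sum is over the regular steps in $[a+1,b-1]$.

\begin{lemm}\label{l:decay}
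For $b-a\ge2$ we have $\partial_a\partial_bV(a,b)\le Ce^{-m(a,b)}$.
\end{lemm}

\begin{proof}
Choose $t\in[a+1,b-1]$ so that the steps on each side of $t$ contribute at least $m/2-C$ to $m=m(a,b)$. Put $Q^-=Q(a,t)$ and $Q^+=Q(t,b)$. Take a basis in which $Q^-=\operatorname{diag}(\beta_1,\beta_2)$ and $Q^+=I-Q^-$. Then $\det Q^\pm\le Ce^{-m}$. Since $q_a\le CQ^-$ and $q_b\le CQ^+$, it remains to note that
\[
\tr(Q^-Q^+)=\sum_j\beta_j(1-\beta_j)\le2(\det Q^-+\det Q^+).\qedhere
\]
\end{proof}

\begin{lemm}\label{l:periodic}
Suppose that $q_{t+T}=P^*q_t$ and that the steps are $T$-periodic. Let $m_\infty$ be the sum of $\min(U_i^+(-\infty),U_i^-(\infty))$ over the regular steps of one period.
\begin{enumerate}
\item If $m_\infty>0$, then $P$ is an $e^{m_\infty}$-saddle.
\item There is a junction $j$ with $m(t_j,t_j+T)\le m_\infty+\eps T+C$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\mu_1,\mu_2$ be the eigenvalues of $P$. Summing over all steps of a period and using periodicity gives
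\begin{equation}\label{e:lyap}
\sum_iU_i^+(-\infty)=\lim_{k\to\infty}\frac{V(0,kT)}k=\log^+|\mu_1|+\log^+|\mu_2|.
\end{equation}
The same holds for $U_i^-(\infty)$ and $P^{-1}$. This proves (1).

For $L\ge1$ define $m_L$ like $m_\infty$, using $\min(U_i^+(t_i-L),U_i^-(t_{i+1}+L))$. It decreases continuously to $m_\infty$. With determinants taken relative to $q_{t_j}$, put
$$
\Delta_j(L)=V(t_j-L,t_j)+V(t_j,t_j+L)-V(t_j-L,t_j+L).
$$
If $t_i\ge t_j+L$, then $U_i^+(t_j)\le U_i^+(t_i-L)$. For $t_j<t_i<t_j+L$ this holds up to the error $U_i^+(t_j)-U_i^+(t_j-L)$. Over the regular steps these errors sum to at most $\Delta_j(L)+C$. Arguing symmetrically at $t_j+T$, we get
$$
m(t_j,t_j+T)\le m_L+2\Delta_j(L)+C.
$$
Let $L_0$ be a large constant. If $m_{L_0}\le m_\infty+\eps T$, we are done. Otherwise choose $L\ge L_0$ with $m_L=m_\infty+\eps T$. It suffices to find $j$ with $\Delta_j(L)\le C$.

By averaging, the steps in some interval $[t',t'']$ of length $L_0/2$ have terms of $m_L$ summing to at least $\eps L_0/4$. The terms are bounded, so some junction $t_j$ splits this sum into two parts, each at least $3$. Put
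$$
Q^-=Q(t''-L,t_j),\quad Q^+=Q(t_j,t'+L),\quad q^-=Q(t',t_j),\quad q^+=Q(t_j,t'').
$$
Then $q^\pm\le Q^\pm$, and by monotonicity $\det(Q^\mp+q^\pm)\ge100\det Q^\mp$.

Diagonalize $Q^\pm$ as in Lemma \ref{l:decay}, with $\beta_1\ge\beta_2$. Since $\det Q^\pm\le0.01$, we have $\beta_1\ge0.9$ and $\beta_2\le0.1$. Hadamard's inequality gives
$$
q^+_{22}\ge89\beta_2\ge89q^-_{22},\qquad q^-_{11}\ge89(1-\beta_1)\ge89q^+_{11}.
$$
Hence $(q^\pm_{12})^2\le q^-_{11}q^+_{22}/89$, and
$$
\det(q^-+q^+)\ge\tfrac12q^-_{11}q^+_{22}\ge\det Q^-\det Q^+.
$$
In an arbitrary basis this says that $\det Q^-\det Q^+/\det(Q^-+Q^+)\le\det Q(t',t'')$. Relative to $q_{t_j}$ the right side is bounded. Moving the endpoints by at most $L_0$, we obtain $\Delta_j(L)\le C$.
\end{proof}

\begin{lemm}\label{l:count}
For a word $w$ of length $T$ and $m_0\ge0$, the set $\{x\in K_w:m(0,t_n)\le m_0\}$ is covered by $Ce^{(h/2+O(\eps))T+m_0}$ cylinders.
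\end{lemm}

\begin{proof}
At the cost of a factor $e^{\eps T}$, fix the integer parts of $U_i^+=U_i^+(0)$ and $U_i^-=U_i^-(t_n)$ for the steps occurring in $m(0,t_n)$. We cover the resulting set inductively by charts $\psi$. At stage $i$ we require that the image of $\psi$ after $i$ steps is a chart and that $Q(0,t_i)(d\psi\,\xi)\le|\xi|^2$.

On our set $Q(0,t_{i+1})\le e^{2U_i^+}Q(0,t_i)$. By Lemmas \ref{l:Y}(3) and \ref{l:cells}(1), the relevant points of each image lie in
$$
\exp\big(O(\eps)\ell_i+\min(h\ell_i,2U_i^+)\big)
$$
cells. A step which is not regular needs $e^{2\eps\ell_i}$ cells, and a regular first or last step needs $C$ cells. Apply Lemma \ref{l:cells}(2) to each cell. On the new charts $Q(0,t_{i+1})(d\psi\,\xi)\le\Lambda\ell_i|\xi|^2$, and a subdivision completes the induction.

So $C\exp(O(\eps)T+\sum\min(h\ell_i,2U_i^+))$ cylinders suffice. Reversing time gives the same bound with $U_i^-$. Take the geometric mean of the two bounds and use
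\[
\min(h\ell_i,2U_i^+)+\min(h\ell_i,2U_i^-)\le h\ell_i+2\min(U_i^+,U_i^-).\qedhere
\]
\end{proof}

\section{Removing the signs}\label{s:signs}

A supertrace on forms counts a saddle $P$ with the sign $\sgn\det(I-P)=-\sgn\mu_u$. We compensate by the weight $\tr P/|\mu_u|$, which we now expand into products.

Fix $R$ large depending on $N$. For junctions $a<b$ and $i\le j$ put
$$
\Gamma(a,b)=e^{V(t_a-R,t_a)-V(t_a-R,t_b)},\qquad
\Phi_{ij}=\int_{t_{i-1}-R}^{t_i-R}\int_{t_j}^{t_{j+1}}\partial_s\partial_tV(s,t)\,dt\,ds\ge0.
$$
Then
\begin{equation}\label{e:Gamma}
\log\Gamma(a,b)=\sum_{a\le j<b}\log\Gamma(j,j+1)+\sum_{a<i\le j<b}\Phi_{ij}.
\end{equation}
Declare each \emph{bond} $(i,j)$ open, independently, with probability $p_{ij}=1-e^{-\Phi_{ij}}$. An open bond \emph{covers} the junctions $i,\dots,j$. For a word $\beta$ with $n$ steps, let $\varpi_\beta(x)$ be the probability that the bonds with $0<i\le j<n$ cover all of $1,\dots,n-1$. Define
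$$
\omega_\beta=g_\beta\,\varpi_\beta\,\Gamma(0,n)\,df_\beta .
$$
Words used in this way are called \textbf{blocks}. We write $df_\beta$ as a matrix in a smooth frame of $T\Sigma$ which is orthonormal for $Q(-R,0)$. Then $\|\Gamma(0,n)df_\beta\|\le1$, because
$$
Q(t_n-R,t_n)\le Q(-R,t_n)\le\Gamma(0,n)^{-2}Q(-R,0).
$$

\begin{lemm}\label{l:cover}
(1) On $K_\beta$ we have $\varpi_\beta\le Ce^{O(\eps)|\beta|-m(0,t_n)}$.

(2) Let $x\in\Sad(w)$. Extend its steps periodically and take bonds and junctions modulo $n$. The probability that all junctions are covered is at most $Ce^{O(\eps)|w|-m_\infty}$.
\end{lemm}

\begin{proof}
(1) Put $e_l=\min(U_l^+(-R),U_l^-(t_n))$ for the steps occurring in $m(0,t_n)$, and $e_l=0$ for the others. Then $\sum e_l\ge m(0,t_n)-\Lambda R$. Call $[t_i-R,t_j]$ the window of the bond $(i,j)$. By Lemma \ref{l:decay},
$$
p_{ij}\le C\ell_{i-1}\ell_j\exp\Big(-\sum_{\text{steps $l$ in the window}}e_l\Big),
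$$
with $C$ independent of $R$.

Suppose that $1,\dots,n-1$ are covered. Choose a minimal family of open bonds whose windows contain $t_1,\dots,t_{n-1}$. No point lies in three of these windows, so there are $k\le2t_n/R+2$ of them. A step with $e_l\neq0$ which lies in none of them starts where one of them ends, so there are at most $k$ such steps. The family has distinct left endpoints and distinct right endpoints, and is determined by these two sets. Summing over the families gives
$$
\varpi_\beta\le4^nC^{2t_n/R+2}\Big(\prod_i\ell_i^2\Big)e^{-\sum e_l}.
$$
This proves (1) when $R$ is large.

(2) We may assume $m_\infty\ge1$. Lemma \ref{l:decay} gives $\partial_a\partial_bV\le C\exp(-\lfloor(b-a)/t_n\rfloor m_\infty)$. So the bonds with windows of length at least $t_n$ have total probability at most $Ct_n^2e^{-m_\infty}$. For the other bonds, repeat the argument of (1) on the circle, with $e_l$ the terms of $m_\infty$. There are now at most $n4^n$ families.
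\end{proof}

Let $\Omega^j$ be the space of smooth $\mathbb C^2$-valued $j$-forms on $\mathbb T^2$. Write $\tr_j$ for the trace on $\Omega^j$, and $\Str=\tr_0-\tr_1+\tr_2$. Let $\Pi_\eta$ be convolution with $\nu_\eta$. For blocks $\beta_1,\dots,\beta_p$ of total length $T$ put
$$
M_\beta u=\omega_\beta^{\mathsf T}f_\beta^*u,\qquad
\mathcal L(\beta_1,\dots,\beta_p)=\Str(M_{\beta_1}\Pi_\eta\cdots M_{\beta_p}\Pi_\eta).
$$
A nonempty set $J\subset\mathbb Z/n$ of junctions cuts a word $w$ cyclically into blocks. We denote the corresponding supertrace by $\mathcal L(w,J)$.

\begin{lemm}\label{l:trace}
For every word $w$ of length $T$,
$$
\Big|\sum_{x\in\Sad(w)}g_w(x)+\sum_{J\ne\emptyset}\mathcal L(w,J)\Big|\le Ce^{(h/2-\sigma+O(\eps))T}.
$$
\end{lemm}

\begin{proof}
We may assume that $T$ is large. The supertrace of $u\mapsto\omega F^*\Pi_\eta u$ is
$$
\int\tr\omega(x)\,\det(I-dF(x))\,\nu_\eta(x-F(x))\,dx.
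$$
Fix $J$ and rotate $w$ so that $0\in J$. By the area formula, $\mathcal L(w,J)$ is the expected value of $\sum\sgn\det(I-dF)\tr(\omega_{\beta_p}\cdots\omega_{\beta_1})$. Here $F$ is the perturbation of $f_w$ with translations at $J$, and the sum is over its fixed points.

Suppose that a contributing fixed point $x$ is not the continuation of a $\kappa$-saddle. Then $P=df_w(x)$ is not a $3\kappa$-saddle, and $|f_w(x)-x|\le\eta^{1/2}$. Extend the steps and the forms $q_t$ from $[0,t_n]$ periodically, using $P$. Over two periods they agree with those of the true orbit of $x$, up to a relative error $\eta^{1/3}$. By Lemma \ref{l:periodic}, some $x_j$ lies in the set of Lemma \ref{l:count} for a rotation of $w$, with $m_0=O(\eps)T+C$. So the perturbed orbit follows one of $Ce^{(h/2+O(\eps))T}$ sequences of enlarged cells. By Lemma \ref{l:few} these fixed points give an acceptable error, even after summing over the $2^n$ sets $J$.

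The other fixed points may be replaced by the points of $\Sad(w)$, with total error $Ce^{\Lambda T}\eta^{1/2}$. At $x\in\Sad(w)$, with $P=df_w(x)$, formula \eqref{e:lyap} gives
$$
\sum_{j\bmod n}\log\Gamma(j,j+1)+\sum_{(i,j)\bmod n}\Phi_{ij}=-\log|\mu_u|.
$$
Together with \eqref{e:Gamma}, this shows that
$$
\tr(\omega_{\beta_p}\cdots\omega_{\beta_1})=g_w(x)\frac{\tr P}{|\mu_u|}\,\mathbb P(J\text{ is the set of uncovered junctions}).
$$
Now $\sgn\det(I-P)\tr P/|\mu_u|=-1-\mu_s/\mu_u$, and $|\mu_s/\mu_u|\le e^{-2m_\infty}$. By Lemma \ref{l:cover}(2), the contribution of $x$ summed over $J$ is $-g_w(x)$, up to an error $C|g_w(x)|e^{O(\eps)T-m_\infty}$. By Lemmas \ref{l:periodic}, \ref{l:count} and \ref{l:few}, at most $Ce^{(h/2+O(\eps))T+m_0}$ of the points with $g_w(x)\ne0$ have $m_\infty\le m_0$. Summing over the integers $m_0\le\Lambda T$ finishes the proof.
\end{proof}

\section{The half entropy estimate}\label{s:half}

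Write $\langle u,v\rangle=\int u^{\mathsf T}\wedge v$. In this section we prove

\begin{prop}\label{p:half}
Let $\alpha>0$ be small enough and put $\Pi=\Pi_\alpha$. For all blocks $\beta_1,\dots,\beta_p$ of total length $T$ and all $u,v\in\Omega^1$,
\begin{align}
|\langle M_{\beta_1}(1-\Pi)M_{\beta_2}\cdots(1-\Pi)M_{\beta_p}u,v\rangle|&\le Ce^{(h/2-\sigma+O(\eps))T}\|u\|_{C^1}\|v\|_{C^1},\label{e:A}\\
\Big|\Str\prod_{t=1}^p(1-\Pi)M_{\beta_t}\Pi_\eta\Big|&\le Ce^{(h/2-\sigma+O(\eps))T}.\label{e:B}
\end{align}
\end{prop}

For the rest of the section we multiply $g_\beta$ and $\omega_\beta$ by $e^{(\sigma-\eps)|\beta|}$. Then $\|\omega_\beta\|\le\varpi_\beta\le1$, and $\sigma$ disappears from the estimates.

Fix a large $T_0$ and call $\beta$ \emph{short} if $|\beta|\le T_0$. Put $h_\beta=h|\beta|$ for short blocks and $h_\beta=h|\beta|/2$ for the others. There are cylinders $B$ and numbers $b_B\in[e^{-\Lambda|\beta|},1]$ such that every $x\in K_\beta$ lies in some $B$ with $\varpi_\beta(x)\le b_B$, and
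\begin{equation}\label{e:mass}
\sum_Bb_B\le e^{h_\beta+O(\eps)|\beta|}.
\end{equation}
For short blocks, take $b_B=1$ and use Lemma \ref{l:cells}(1). For the others, sort the points by the integer part of $m(0,t_n)$ and use Lemmas \ref{l:count} and \ref{l:cover}(1). The constant $C$ in these lemmas is absorbed because $T_0$ is large.

Call a chart \emph{adapted} to $\beta$ if all its images along the steps of $\beta$ are charts, as in Lemma \ref{l:cells}(2). By that lemma, the part of any chart which lies in a cylinder is covered by $e^{O(\eps)|\beta|}$ adapted charts.

We also need a description of $d\omega_\beta$. Let $H_1,H_2,\dots$ be the functions $\log(p_{ij}+e^{-\Lambda|\beta|})$ together with the real and imaginary parts of the entries of $g_\beta\Gamma(0,n)df_\beta$. There are $O(n^2)$ of them, and $|H_l|\le\Lambda|\beta|$. The probability $\varpi_\beta$ is affine and increasing in each $p_{ij}$, so $0\le\partial\varpi_\beta/\partial p_{ij}\le\min(1,\varpi_\beta/p_{ij})$. Therefore
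\begin{equation}\label{e:domega}
d\omega_\beta=\sum_lc_l\,dH_l,\qquad\|c_l\|\le Cb_B\ \text{ wherever }\varpi_\beta\le b_B.
\end{equation}

Each $H_l$ is a monotone function of a quotient $G_1/\sqrt{G_2}$, where $G_2\ge C^{-1}e^{-\Lambda|\beta|}$ and $G_1,G_2$ have $C^r$ norm at most $Ce^{\Lambda|\beta|}$ on adapted charts. Indeed, $\Gamma^2$ and $(1-p_{ij})^2$ are ratios of products of determinants of the forms $Q$. These forms are built from $d\varphi^t$, which on an adapted chart is a product of $O(|\beta|)$ factors of size at most $\Lambda$ with bounded $C^r$ norms. The probabilities $p_{\ell,j}$ are affine in each of the $O(\ell)$ values of $\chi^2$ along a step, so their derivatives grow polynomially in $\ell$.

Thus polynomial approximation of $G_1,G_2$ applies with any $T\ge|\beta|$. On each subcube it replaces $H_l$ by a function almost all of whose level sets lie in proper algebraic sets of bounded degree.

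For a function $u$ let $\|u\|$ be the supremum norm. For a $1$-form let $\|u\|=\sup_\psi\int|\psi^*u|$, where $\psi$ runs over one-dimensional charts. Then $C^{-1}\|u\|_{L^1}\le\|u\|\le\|u\|_{L^\infty}$. Put $M'_\beta=dM_\beta-M_\beta d=d\omega_\beta^{\mathsf T}\wedge f_\beta^*$.

\begin{lemm}\label{l:norms}
The norm of $M_\beta$ is at most $1$ on $\Omega^0$ and at most $e^{h_\beta+O(\eps)|\beta|}$ on $\Omega^1$. The norm of $M'_\beta:\Omega^0\to\Omega^1$ is at most $Ce^{(h/2+O(\eps))|\beta|}$. The transposes of $M_\beta,M'_\beta$ with respect to $\langle\cdot,\cdot\rangle$ obey the same bounds on $\Omega^0$ and $\Omega^1$.
\end{lemm}

\begin{proof}
The first bound is clear. For the second, cover the part of a curve in each cylinder by adapted charts and use \eqref{e:mass}. For the third, also use \eqref{e:domega}: by polynomial approximation, the variation of $H_l$ along an adapted chart is at most $Ce^{\eps|\beta|}$. Up to locally constant signs, the transposes are the analogous operators for $f_\beta^{-1}$, and Lemma \ref{l:cells}(2) holds in both directions of time.
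\end{proof}

\begin{lemm}\label{l:cyclic}
For $i\in\mathbb Z/k$, let $p_i^\pm$ be given by a strictly monotone polynomial of degree at most $r$ on each of $n_i^\pm\ge1$ compact intervals with disjoint interiors. Then the system $p_i^+(y_i)=p_{i+1}^-(y_{i+1})$, $i\in\mathbb Z/k$, has at most $C_{k,r}(\prod n_i^++\prod n_i^-)$ nondegenerate solutions.
\end{lemm}

\begin{proof}
Each choice of intervals gives at most $r^k$ such solutions. Drop the equation with $i=k$. If the others are solvable in the chosen intervals, consider the solution with the largest $y_1$. By monotonicity some $y_i$ is an endpoint. This endpoint, the intervals for $p_j^+$ with $j<i$, and those for $p_j^-$ with $j>i$ determine all the $y_j$. They therefore determine the remaining intervals up to $2^k$ choices. So the number of relevant choices is at most
$$
C_k\sum_in_1^+\cdots n_{i-1}^+(n_i^++n_i^-)n_{i+1}^-\cdots n_k^-.
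$$
We may rotate the indices beforehand so that each partial sum of the numbers $\log(n_i^+/n_i^-)$ is at most the corresponding multiple of their mean. Then each product above is at most $\max(\prod n_i^+,\prod n_i^-)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:half}]
\textbf{1. Paths.} Let $\mathsf t_v$ be translation by $v$ and put
$$
S=S_\alpha=-\int\!\!\int_0^1\iota_v\mathsf t_{sv}^*\,ds\,\nu_\alpha(v)\,dv,\qquad\text{so that}\qquad dS+Sd=1-\Pi.
$$
In the norms above, $\Pi$ and $S:\Omega^1\to\Omega^0$ have norm at most $1$. On $L^\infty$ the norm of $S$ is at most $\alpha$. Since $\nu$ is radial, $S=d^*\Delta^{-1}(1-\Pi)$, and $\Pi$ and $S$ are their own transposes up to sign.

Let $M_t=M_{\beta_t}$ when proving \eqref{e:A}, and $M_t=M_{\beta_t}\Pi_\eta$ when proving \eqref{e:B}. Put $M_t'=dM_t-M_td$. On $\Omega^j\oplus\Omega^{j+1}$, $j=0,1$, consider
$$
\mathbf M_t=\begin{pmatrix}M_t&0\\-M'_t&M_t\end{pmatrix},\qquad
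\mathbf A=\begin{pmatrix}1-\Pi&S\\0&0\end{pmatrix},\qquad
\mathbf B=\begin{pmatrix}0&-S\\0&1-\Pi\end{pmatrix}.
$$
The maps $u\mapsto(u,-du)$ and $(u,v)\mapsto du+v$ form a split exact sequence
\begin{equation}\label{e:exact}
0\to\Omega^j\to\Omega^j\oplus\Omega^{j+1}\to\Omega^{j+1}\to0.
\end{equation}
Both maps intertwine $\mathbf M_t,\mathbf A,\mathbf B$ with $M_t,dS,Sd$ respectively.

For $I\subset\{1,\dots,p\}$ let $W_I=\prod_tR_tM_t$, where $R_t=dS$ for $t\in I$ and $R_t=Sd$ otherwise. Let $\mathbf W_I$ be the corresponding product of matrices. Then $W:=\prod_t(1-\Pi)M_t=\sum_IW_I$. Let $T(I)$ be the total length of the short blocks $\beta_t$ with $t\in I$, and let $T_s$ be that of all the short blocks.

Each entry of $\mathbf W_I$ is a signed sum of at most $4^p$ products of matrix entries, which we call \emph{paths}. A path with $k$ factors $S$ has at most $k+1$ factors $M'_t$. A factor $M_t$ which acts in the lower degree has $t\in I$. One which acts in the upper degree has $t\notin I$, unless it stands next to an $S$.

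\smallskip\noindent\textbf{2. The bound for one path.} Call a path \emph{admissible} for a given $j$ if the short blocks whose $M_t$ acts on $1$-forms have total length at most $T_s/2+(k+1)T_0$. For such a path $\mathcal P$,
$$
|\langle\mathcal Pu,v\rangle|\le C^{k+1}\min\big(e^{(h/2+O(\eps))T},\ \alpha^ke^{\Lambda T}\big)\|u\|_{L^\infty}\|v\|_{L^\infty},
$$
with $C$ independent of $\alpha$. The first bound is Lemma \ref{l:norms}, applied to the transpose if $j=1$. The second is the trivial bound on $L^\infty$. Take their geometric mean with weights $1-\eps$ and $\eps$, and choose $\alpha$ with $C\alpha^\eps\le1$. We get
\begin{equation}\label{e:path}
|\langle\mathcal Pu,v\rangle|\le Ce^{(h/2+O(\eps))T}\|u\|_{L^\infty}\|v\|_{L^\infty}.
\end{equation}
The same proof applies if some factors $1-\Pi$ are replaced by $1$ or $\Pi$, or some factors $S$ by $S_{\alpha'}$ with $\alpha'\le\alpha$. It also applies to a diagonal path which is rotated cyclically and opened by deleting one such factor.

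For \eqref{e:A}, omit the factor $R_1$. If $T(I)\le T_s/2$, compute $W_I$ on $\Omega^1$ from the first map in \eqref{e:exact} with $j=1$. Otherwise compute it from the second map with $j=0$. In both cases every path is admissible, and at most one $d$ falls on $u$ or $v$. So \eqref{e:path} gives \eqref{e:A}.

\smallskip\noindent\textbf{3. The supertrace.} Let $\mathcal I$ be the family of proper subsets $I$ with $T(I)\le T_s/2$. It contains $\emptyset$ and is closed under taking subsets. By \eqref{e:exact}, the trace of $\mathbf W_I$ is $\tr_{j,j+1}\mathbf W_I=\tr_jW_I+\tr_{j+1}W_I$. Since $dS=0$ on $\Omega^0$ and $Sd=0$ on $\Omega^2$,
$$
\sum_{I\in\mathcal I}(\tr_{0,1}-\tr_{1,2})\mathbf W_I=\tr_0W.
$$
On the left, the only path without $S$ has $I=\emptyset$, and it contributes $\tr_1W-\tr_2W$. So $\Str W$ is the sum of the contributions of the paths with $k\ge1$.

Fix such a path $\mathcal P$. Let $I_1$ be the set of positions of $S$, and $I_0$ the set of positions where $1-\Pi$ acts in the lower degree. The path occurs in $\mathbf W_I$ exactly when $I_0\subset I\subset I_0\cup I_1$, with a sign which alternates with the number of elements of $I$. These occurrences cancel unless $I_0\in\mathcal I$ and $I_0\cup I_1\notin\mathcal I$. In that case $\mathcal P$ is admissible for \emph{both} $j=0$ and $j=1$. It remains to bound $(\tr_{0,1}-\tr_{1,2})\mathcal P$ for these paths.

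Expand every factor $1-\Pi$. If a term contains a factor $\Pi$, compute its trace in the Fourier basis and use \eqref{e:path}. This leaves the term in which each $1-\Pi$ is replaced by $1$.

Suppose that $k\ge\eps^{-3}$. Replace the factors $S$ one at a time by $S_{\alpha'}$, where $\alpha'=\min(\alpha,e^{-\eps T})$. The Fourier multiplier of $S_\alpha-S_{\alpha'}$ has $\ell^1$ norm at most $Ce^{2\eps T}$, so by \eqref{e:path} each replacement gives an acceptable error. The final trace contains a factor $\Pi_\eta$, so it is at most $C\eta^{-2}(C\alpha')^ke^{\Lambda T}\le C$.

\smallskip\noindent\textbf{4. Paths with $1\le k<\eps^{-3}$.} We may assume that $T$ is large. We must bound $\Str(\mathcal B_1S\cdots\mathcal B_kS)$, where $\mathcal B_i$ is a product of factors $M_t$ and exactly one factor $M'_t$. Call the block of the latter $\beta^i$. The factors to its left form the \emph{left arm} and act in the upper degree. Those to its right form the \emph{right arm} and act in the lower degree.

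The $i$-th factor $S$ is an average over vectors $v_i\ne0$. Each $\Pi_\eta$ not next to an $S$ is an average of translations. Fix all these vectors. Then $\mathcal B_iu=a_i\wedge F_i^*\Pi_\eta u$ for a map $F_i$ and a matrix-valued $1$-form $a_i$. Regarding $\nu_\eta$ as a $2$-form, the supertrace is
\begin{equation}\label{e:Lef}
\pm\int_{[0,1]^k\times(\mathbb T^2)^k}\tr\big(a_1(x_1)\wedge\dots\wedge a_k(x_k)\big)\wedge\bigwedge_{i\in\mathbb Z/k}\big(x_{i+1}-F_i(x_i)-s_iv_i\big)^*\nu_\eta .
\end{equation}
To see this, write all but the last $\Pi_\eta$ as averages of translations. The operator becomes $u\mapsto\pm\int_sa\wedge F^*\Pi_\eta u$, for a $k$-form $a$ and a map $F(s,x)$. Expanding $a\wedge(dx^1-dF^1)\wedge(dx^2-dF^2)$ gives its three traces with alternating signs. Then use the intermediate points $x_i$ as variables in place of the translations.

We bound \eqref{e:Lef} by the integral of the absolute value, taking as the $i$-th variable the point at the start of $\beta^i$. Apply \eqref{e:mass} and \eqref{e:domega} to $\beta^i$, cover its cylinders by adapted charts, and apply polynomial approximation to the $H_l$. The error is at most $C(e^{\Lambda T}\eta^{-3})^ke^{-T/\eps^5}\le C$, and the subdivisions cost a factor $Ce^{k\eps^4T}\le Ce^{\eps T}$. Next use the coarea formula for the $k$ functions $H_l$, and cover their level sets by Proposition \ref{p:YG}(2). This bounds \eqref{e:Lef} by
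\begin{equation}\label{e:reduced}
C+Ce^{O(\eps)T}\Big(\prod_ie^{h|\beta^i|/2}\Big)\sup\mathcal J,
\end{equation}
where
$$
\mathcal J=\int_{[0,1]^{2k}}\prod_ib_i^-(y_i)b_i^+(y_i)\,\Big|\bigwedge_i\big(x_{i+1}^-(y_{i+1})-x_i^+(y_i)-s_iv_i\big)^*\nu_\eta\Big|.
$$
The supremum is over one-dimensional charts adapted to the $\beta^i$, with parameters $y_i$. The curves $x_i^-$ and $x_i^+$ are their images at the outer ends of the left and right arms. The weights $b_i^\pm$ are the products of the $\|\omega_\beta\|$ along these arms.

Let $A_i^\pm$ be the product of $e^{h_\beta+O(\eps)|\beta|}$ over the corresponding arm. Apply \eqref{e:mass} and Lemma \ref{l:cells}(2) block by block along the arm. This gives intervals on which $x_i^\pm$ is an affinely rescaled chart. They carry weights in $[e^{-\Lambda T},1]$ of sum at most $A_i^\pm$, and every $y$ with $b_i^\pm(y)>0$ lies in an interval of weight at least $b_i^\pm(y)$.

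Sort the intervals into $O(T)$ dyadic classes by weight, and fix one class for each arm, with weight about $w_i^\pm\le1$. It has at most $2A_i^\pm/w_i^\pm$ intervals, which we may trim to have disjoint interiors. Apply polynomial approximation to $x_i^\pm$, again with bounded total error.

By the area formula, the unweighted integral over these classes is an average, over $v'_1,\dots,v_k'$, of the number of nondegenerate solutions of
$$
x_{i+1}^-(y_{i+1})=x_i^+(y_i)+s_iv_i+v_i',\qquad i\in\mathbb Z/k.
$$
Project the $i$-th equation along $v_i$. We may choose the approximating polynomials to have nonconstant projections, and cut the intervals at their critical points. Then Lemma \ref{l:cyclic} applies with $n_i^\pm\le Ce^{\eps^4T}A_i^\pm/w_i^\pm$. Multiplying by $\prod w_i^+w_i^-$ and summing over the classes gives
$$
\mathcal J\le Ce^{O(\eps)T}\Big(\prod_iA_i^++\prod_iA_i^-\Big).
$$
The path is admissible for both values of $j$. So the short blocks in the left arms have total length at most $T_s/2+C$, and so do those in the right arms. Thus \eqref{e:reduced} is at most $Ce^{(h/2+O(\eps))T}$, which proves \eqref{e:B}.
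\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Proposition \ref{p:main}]
We work on a bounded connected open subset of the domain which reaches far into $\Re\lambda\gg1$. There are at most $e^{O(\eps)T}$ sequences of blocks of total length at most $T$. So for small $\eps$, terms of size $Ce^{(h/2-\sigma+O(\eps))T}$ sum to a holomorphic function on this set. We write $\equiv$ for equality, where $\Re\lambda\gg1$, modulo such functions. By Lemma \ref{l:trace},
$$
\log Z\equiv\sum_w\frac1n\sum_{J\ne\emptyset}\mathcal L(w,J)=\sum_{p\ge1}\frac1p\sum_{\beta_1,\dots,\beta_p}\mathcal L(\beta_1,\dots,\beta_p).
$$
Insert $1=\Pi+(1-\Pi)$ before each $M_{\beta_t}$. By \eqref{e:B} we may drop the terms with no factor $\Pi$. In the others $\Pi$ is smoothing, and $1-\Pi_\eta:C^1\to C^0$ has norm $O(\eta)$. So we may remove all the $\Pi_\eta$, with error $Ce^{\Lambda T}\eta$. Grouping the factors between successive $\Pi$ gives
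$$
\log Z\equiv\sum_{j\ge1}\frac1j\Str(\Pi\mathcal G)^j,\qquad
\mathcal G=\sum_{p\ge1}\sum_{\beta_1,\dots,\beta_p}M_{\beta_1}(1-\Pi)M_{\beta_2}\cdots(1-\Pi)M_{\beta_p}.
$$
The norm of $M_\beta$ is at most $e^{(\eps-\sigma)|\beta|}$ on bounded functions and on integrable $2$-forms. So the traces in degrees $0$ and $2$ sum absolutely and may be dropped. In degree $1$, \eqref{e:A} shows that $\Pi\mathcal G:C^1\to C^\infty$ is holomorphic on our set. It is therefore a holomorphic family of trace class operators on the Sobolev space $H^3$. We conclude that $Z=e^{\mathcal H}\det(1-\Pi\mathcal G|_{\Omega^1})$ with $\mathcal H$ holomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Convergence follows from \eqref{e:apriori}. Take $\sigma,\eps,N$ as in Proposition \ref{p:main}. Every crossing of $\Sigma_0$ is marked, so the second bound in \eqref{e:apriori} shows that $\zeta(\lambda,z)$ converges for $\Re\lambda>\sigma$ and small $|z|$. By analytic continuation, \eqref{e:Z} holds there.

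Fix $\lambda$. The root $\vartheta=1$ is simple and the other roots satisfy $|\vartheta|<1$. So \eqref{e:Z} continues $\zeta(\lambda,\cdot)$ meromorphically to larger and larger discs, up to $|z|^{N+1}<2$.

Suppose that it has a pole $z_0$. Since $Z$ is holomorphic, for every $c$ there is a root $\vartheta\ne1$ with $\zeta(\lambda,\vartheta z_0)=0$. But each $\vartheta\ne1$ is a root for at most one $c$, and there are only countably many zeros. So there is no pole. By Hartogs' lemma $\zeta(\lambda,z)$ is jointly holomorphic, and in particular $\zeta(\lambda,1)$ is holomorphic for $\Re\lambda>\sigma$.

The logarithms of $\zeta(\lambda,1)$ and $\zeta(\lambda)$ differ only by terms from nonprimitive $\kappa$-saddles. If a $d$-fold orbit, $d\ge2$, is a $\kappa$-saddle, then the $\lfloor d/2\rfloor$-fold one is a $\kappa^{1/3}$-saddle. By \eqref{e:apriori}, there are thus at most $Ce^{(h/2+O(\eps))T}$ such terms with period at most $T$. So the difference is holomorphic for $\Re\lambda>\sigma$. Letting $\sigma\to h/2$ gives the continuation.

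Finally, $\mathcal G$ does not involve $\kappa$. So the functions $Z$ for two values of $\kappa$ have a nonvanishing holomorphic ratio. By \eqref{e:Z} and the same induction on discs, so do the functions $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
We build a tangency between two horseshoes. Let $L$ be large. Put $d_i=1$ for $i\in\{4,16,64,\dots\}$, $d_i=0$ for the other $i\ge1$, and $d=\sum d_iL^{-i}$. On two copies $A,B$ of $(-\frac14,\frac14)^2$ define an injective area preserving partial map $(x,y)\mapsto(x',y')$ by the branches
$$
\begin{array}{ll}
A\to A,\ B\to B:&x=(a+x')/L,\quad y'=(a+y)/L,\quad a\in\{1,2\};\\[2pt]
B\to A:&x=(4+x')/L,\quad y'=(-1+y)/L;\\[2pt]
A\to B:&x=(4+\xi)/L,\quad x'=y+d-\xi^2,\quad y'=(-1-\xi)/L,\quad|\xi|<\tfrac14.
\end{array}
$$
We call the last branch the fold. On full orbits $|x|,|y|\le5/L$, so the maximal invariant set is compact. Suspend the map, giving the branches $A\to A$ and $B\to B$ time $1$, and the other two a total time $\tau\in\mathbb N$.

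We close up the flow using a Lyapunov function, as in \cite{WY}. Let $\mathcal U$ be a compact neighborhood of the invariant set with smooth boundary. The orbit of each point of $\partial\mathcal U$ leaves $\mathcal U$ in one direction of time. Summing functions supported in flow boxes around these orbits, we get $\Upsilon$ with $X\Upsilon\ge0$ on $\mathcal U$ and $X\Upsilon>0$ on $\partial\mathcal U$. Embed $\mathcal U$ in a closed manifold. Outside $\mathcal U$, extend $\Upsilon$ as a Morse function and $X$ as a gradient-like field. The only new recurrent points are hyperbolic fixed points.

Consider a closed orbit passing through the fold, with successive parameters $\xi_j$. At the $j$-th passage, let $u$ be the preceding string of digits $a$ in $A$, read backwards, and let $v$ be the following string in $B$. Append $-1$ to $u$ and $4$ to $v$. Let $i$ be the first index with $u_i+d_i-v_i\ne0$. An appended digit always makes this number negative, so $i$ exists. We have
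$$
\xi_j^2=y+d-x'=(u_i+d_i-v_i)L^{-i}+O(L^{-i-1}).
$$
So it is necessary that $u_i+d_i>v_i$, and we then call $(u,v)$ \emph{allowed}.

For an allowed pair the right side is affine in $\xi_{j\pm1}$, with coefficients at most $L^{-i-2}$. After a choice of sign, $\xi_j$ is a function of $\xi_{j\pm1}$ with derivatives at most $L^{-2}$. By contraction, every bi-infinite sequence of allowed pairs and signs determines exactly one orbit. Linearizing gives $|\delta\xi_j|\le2L^{-2}\max|\delta\xi_{j\pm1}|$. This excludes multipliers with modulus in $[\kappa^{-1},\kappa]$, so all closed orbits are $\kappa$-saddles.

Put $z=e^{-\lambda}$. At index $i$ there are $2-d_i$ pairs of digits with $u_i+d_i=v_i$, and $1+2d_i$ pairs with $u_i+d_i>v_i$. So the allowed pairs have generating function $F(z)/(1-2z)^2$, and
$$
\zeta(\lambda)=(1-2z)^2-2z^\tau F(z),\qquad\text{where}\quad F(z)=\sum_{i\ge1}(1+2d_i)z^{2i}\prod_{j<i}(2-d_j).
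$$
The series $(1-2z^2)F(z)$ has radius of convergence $2^{-1/2}$, and its nonzero coefficients have density zero. By Fabry's gap theorem, $\Re\lambda=\frac12\log2$ is a natural boundary for $\zeta$.

On the other hand, recurrent orbits are determined by their itineraries and signs. So $h$ is at most the entropy of the symbolic flow in which all pairs are permitted. Thus $\log2\le h\le-\log z_\tau$, where $z_\tau$ is the least positive root of $(1-2z)^2=2z^\tau$. Since $z_\tau\to\frac12$ as $\tau\to\infty$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
Take $O=\emptyset$ and $z=1$. Only finitely many $g_\ell$ are nonzero. Put $M=\sum_\ell g_\ell f_\ell^*$, acting on scalar $1$-forms. The operators $g_\ell f_\ell^*$, regarded as short blocks, satisfy Lemma \ref{l:norms} and hence \eqref{e:A}. So on any bounded subset of $\{\Re\lambda>\sigma\}$, for small $\alpha$, the operator $\mathcal G=M(1-(1-\Pi)M)^{-1}$ extends holomorphically as a map $C^1\to\mathcal D'$. By analytic Fredholm theory,
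$$
(1-M)^{-1}=1+\mathcal G(1-\Pi\mathcal G)^{-1}:\ C^\infty\to\mathcal D'
$$
is meromorphic with poles of finite rank.

Let $u$ be the resolvent applied to $f\in C^\infty(\mathcal M;E)$. For every smooth function $\tau$,
$$
u=\int_0^\tau e^{-\lambda t}(\varphi^t)^*f\,dt+e^{-\lambda\tau}(\varphi^\tau)^*u.
$$
On $\Sigma$, average this over the time $\tau$ of the $N$-th or $(N+1)$-st next mark, with probabilities $c$ and $1-c$. For $v=\chi u|_\Sigma$ we get $v=E_1f+Mv$. The same identity with a partition of unity on $\mathcal M$ gives $u=E_2f+E_3v$. The operators $E_j$ are entire in $\lambda$ and preserve smoothness, and $E_3$ extends to distributions. So the resolvent equals $E_2+E_3(1-M)^{-1}E_1$, and we let $\sigma\to h/2$.
\end{proof}

\end{document}
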